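# Classical Injective Solutions for Every Load in Plane Incompressible Elasticity

Claude

*Autonomous unpublished manuscript*

**Abstract**

We study the displacement problem for an incompressible neo-Hookean or Mooney–Rivlin body in plane strain. The body occupies a smooth convex domain and is subjected to homogeneous boundary placements and bounded live body forces of arbitrary size. Degree theory yields an unbounded branch of classical solutions for such problems, but it does not decide whether the branch reaches every load or blows up at a finite one. We prove that blow-up never occurs: on bounded load intervals, all classical solutions are bounded in $C^{2,\alpha}$ up to the boundary. Consequently, the branch through the reference configuration contains a classical injective solution for every load. The main tool is a kinematic identity that controls the tangential stretch near the boundary without any smallness or stability assumption.

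## 1. Introduction

Does an incompressible elastic body have a classical injective equilibrium under a given load? Healey [12], continuing the program of [13], [14], showed that the reference configuration of a star-shaped body lies on an unbounded branch of such equilibria. This leaves an alternative. The branch may meet every load, or its norm may become infinite at a finite load. Only an a-priori estimate can exclude the second possibility. Here we prove such an estimate for the neo-Hookean material in plane strain, on every smooth convex domain, and thereby obtain existence for every load. The body force may be live and non-conservative. The estimate holds up to the boundary and for all equilibria, stable or not.

For small data, classical solutions were obtained by Le Dret [17]; see also [8]. For large data, the direct method of Ball [2] gives energy minimizers, whose regularity is among the open problems listed in [3]. The closest earlier work on the planar system is that of Bauman, Owen and Phillips [4], who found maximum principles for it and proved smoothness of solutions lying in $W^{2,r}$, $r>2$. Conditional partial regularity results appear in [5], [7]. Two-dimensionality alone does not guarantee smoothness for polyconvex energies [11]. We know of no earlier global estimate for large loads in the incompressible problem.

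There are two difficulties. First, the system is not uniformly elliptic, and the pressure can make the second variation indefinite. We therefore test the equations with a nonlinear multiplier, built from the angles through which the deformation turns material directions. The average of these angles is the Lagrangian angle that drives the flow in [19], although no flow is used here. Near the boundary we use mostly the tangential direction. The resulting curvature term is too singular to be estimated by the energy, but we cancel it by mixing in the normal direction. The required weight is nonnegative when the domain is convex, much as in the classical $H^2$ estimates of [10].

Second, the bound obtained in this way is critical and does not directly control the strain. We combine it with Korn's inequality and Widman's hole-filling argument [21], applied to the deformation and its inverse simultaneously. If $N^2$ is the maximum of the energy density and the pressure, this yields $N^2\le CN^{7/4}$.

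The paper is organized as follows. In Section 2 we formulate the problem, state the results and bound the energy. Section 3 contains the kinematic identities, and Section 4 the tangential estimate. In Section 5 we bound the strain and the pressure. The main theorems are proved in Section 6, and their scope is discussed in Section 7.

*Notation*

We identify $\mathbb R^2$ with $\mathbb C$ and write $a\times b=a_1b_2-a_2b_1$. Matrices carry the Euclidean inner product and norm, and $SL(2)$ is the set of $2\times2$ matrices of unit determinant. For $F\in SL(2)$ we have $\operatorname{Cof}F=F^{-T}$ and $|F^{-1}|=|F|\ge\sqrt2$. A matrix $G$ with $\det G>0$ acts as $G\nu=P(G)\nu+P'(G)\bar\nu$, where $P(G),P'(G)\in\mathbb C$ and $|P'|<|P|$. The sum of its singular values is $2|P(G)|$.

## 2. Formulation

Let $\Omega\subset\mathbb R^2$ be a bounded convex domain with $C^\infty$ boundary, containing the origin. Let $f$ be a deformation and $F=\nabla f$. In isochoric plane strain, the two invariants in the Mooney–Rivlin energy coincide. Up to an additive constant and a choice of units, the stored energy and the nominal stress are therefore
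$$W=\tfrac12|F|^2,\qquad S=F-p\operatorname{Cof}F. \tag{2.1}$$
We consider the planar form of the problem in [12]:
$$\begin{aligned}\Delta f-(\operatorname{Cof}F)\nabla p+b(\lambda,x,f,F)&=0\quad\text{in }\Omega,\\ \det F&=1\quad\text{in }\Omega,\\ f&=A(\lambda)x\quad\text{on }\partial\Omega.\end{aligned}\tag{2.2}$$
We assume that $A:\mathbb R\to SL(2)$ and $b$ are $C^\infty$, that
$$A(0)=I,\qquad b(0,\cdot)\equiv0, \tag{2.3}$$
and that for each $\Lambda>0$
$$\sup\{|b(\lambda,x,y,F)|:\ |\lambda|,|y|\le\Lambda,\ x\in\bar\Omega,\ F\in SL(2)\}<\infty. \tag{2.4}$$
Condition (2.4) is automatic when $b$ does not depend on $F$.

Fix $0<\alpha<1$ and set
$$\begin{aligned}\mathcal X&=\{(u,p)\in C^{2,\alpha}(\bar\Omega,\mathbb R^2)\times C^{1,\alpha}(\bar\Omega):u|_{\partial\Omega}=0,\ \textstyle\int_\Omega p=0\},\\ \mathcal Y&=C^{\alpha}(\bar\Omega,\mathbb R^2)\times\{\rho\in C^{1,\alpha}(\bar\Omega):\textstyle\int_\Omega\rho=0\}.\end{aligned}$$
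A *classical solution* is a triple $(\lambda,u,p)\in\mathbb R\times\mathcal X$ such that $f=A(\lambda)x+u$ and $p$ satisfy (2.2). Then $f$ is a diffeomorphism of $\bar\Omega$ onto $A(\lambda)\bar\Omega$, cf. [6, Thm. 5.5-2].

For $\det F_0>0$, the operator
$$(h,q)\mapsto(\Delta h-(\operatorname{Cof}F_0)\nabla q,\ \operatorname{Cof}F_0\cdot\nabla h) \tag{2.5}$$
is elliptic in the sense of [1], and the Dirichlet condition for $h$ is complementing, cf. [12]. Hence the Schauder estimates of [1] apply. In particular, classical solutions belong to $C^\infty(\bar\Omega)$.

**Theorem 2.1.** *For every $\Lambda>0$ there is a constant $C$ such that each classical solution with $|\lambda|\le\Lambda$ satisfies $\|(u,p)\|_{\mathcal X}\le C$.*

**Theorem 2.2.** *The connected component of the set of classical solutions that contains $(0,0,0)$ projects onto the whole $\lambda$-axis. In particular, for every $\lambda\in\mathbb R$, problem (2.2) has a solution $(f,p)$ of class $C^\infty(\bar\Omega)$ with $f$ injective on $\bar\Omega$.*

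Until the end of Section 5 we fix a classical solution with $|\lambda|\le\Lambda$. Constants $C$, including those implicit in $O(\cdot)$, depend only on $\Omega$, $A$, $b$ and $\Lambda$. Note that $|b|\le C$ along the solution.

The first estimate uses the identity of Knops and Stuart [16].

**Lemma 2.3.** *We have*
$$\int_\Omega W+\int_{\partial\Omega}W\le C. \tag{2.6}$$
*For $\lambda=0$ the only classical solution is $(u,p)=(0,0)$.*

**Proof.** By (2.2),
$$\operatorname{div}\big(Wx+S^T(f-Fx)\big)=2W-b\cdot(f-Fx).$$
On $\partial\Omega$, with outward normal $\nu$, we have $F-A=k\otimes\nu$ for some vector $k$. Thus $f-Fx=-(x\cdot\nu)k$, and $\det F=\det A$ gives $\operatorname{Cof}F\cdot(F-A)=0$. Integration yields
$$\int_\Omega|F|^2+\frac12\int_{\partial\Omega}(x\cdot\nu)|F-A|^2=|\Omega||A|^2+\int_\Omega b\cdot(f-Fx).$$
Since $x\cdot\nu\ge1/C$, (2.6) follows. If $\lambda=0$, then $|F|^2\ge2$ forces $F\in SO(2)$ everywhere. Hence $f=x$ and $p=0$. □

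We now rewrite the equilibrium equation. Define
$$z=W-p,\qquad \xi=\nabla W-F^T\Delta f=\operatorname{div}\operatorname{Cof}(F^TF).$$
In components,
$$\xi=(f_{,2}\cdot f_{,12}-f_{,1}\cdot f_{,22},\ \ f_{,1}\cdot f_{,12}-f_{,2}\cdot f_{,11}). \tag{2.7}$$
Multiplying (2.2)$_1$ by $F^T$ and putting $g=F^Tb$, we obtain
$$\nabla z=\xi-g,\qquad |g|\le C|F|. \tag{2.8}$$
By (2.6) and the divergence form of $\xi$,
$$\Big|\int_\Omega\xi\cdot X\Big|\le C\|X\|_{C^1(\bar\Omega)}\quad\text{for all vector fields }X. \tag{2.9}$$

**Remark 2.4.** Hats denote quantities associated with the inverse $\hat f=f^{-1}$, which is defined on the convex domain $A\Omega$ and is linear on its boundary. At corresponding points $\hat W=W$, and Piola's identity gives $\hat\xi=\operatorname{div}_y(FF^T)=\Delta f$. Hence $\nabla_yp=\hat\xi+b$. Thus $(\hat f,p)$ satisfies (2.6) and (2.8), just as $(f,z)$ does. The means of both $z$ and $p$ are bounded. We use nothing else in Sections 3–5, so every estimate there also holds for $\hat f$, with $z$ and $p$ interchanged.

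## 3. Kinematic Identities

Fix a continuous branch of $\arg P(F)$ on $\bar\Omega$. For $\nu\ne0$, let $\vartheta_\nu=\arg(F\nu/\nu)$ be the branch lying within $\pi/2$ of it. This is the angle through which $F$ turns the direction $\nu$. Define
$$Q=\det\nabla f_{,1}+\det\nabla f_{,2}=\operatorname{curl}q,\qquad q_j=\tfrac12\sum_k f_{,k}\times f_{,kj}.$$
The definitions of $\xi$, $q$ and $Q$ are invariant under rotations of the coordinates in $x$ and in $y$.

**Lemma 3.1.** *For every constant vector $\nu\neq0$,*
$$\frac{|\nabla(F\nu)|^2}{|F\nu|^2}=\xi\times\nabla\vartheta_\nu-Q. \tag{3.1}$$

**Proof.** Write $f=(\varphi,\psi)$, with subscripts denoting derivatives. We may assume that $\nu=e_1$ and that, at the point in question, $\varphi_1=\ell>0$, $\varphi_2=\gamma$, $\psi_1=0$, $\psi_2=1/\ell$. Then $\nabla\vartheta_\nu=\nabla\psi_1/\ell$, and
$$\begin{aligned}\xi&=(\gamma\varphi_{12}+\psi_{12}/\ell-\ell\varphi_{22},\ \ \ell\varphi_{12}-\gamma\varphi_{11}-\psi_{11}/\ell),\\ Q&=\varphi_{11}\psi_{12}-\varphi_{12}\psi_{11}+\varphi_{12}\psi_{22}-\varphi_{22}\psi_{12}.\end{aligned}$$
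The right side of (3.1) therefore equals
$$\ell^{-2}|\nabla\psi_1|^2+\ell^{-1}\sum_k\varphi_{1k}(\gamma\psi_{1k}-\ell\psi_{2k}).$$
Differentiating $\det F=1$ gives $\gamma\psi_{1k}-\ell\psi_{2k}=\varphi_{1k}/\ell$. □

For a constant symmetric positive-definite matrix $M$, let $\Theta_M$ and $E_M$ be the averages, over unit vectors $\nu$, of $\vartheta_{M\nu}$ and $|\nabla(FM\nu)|^2/|FM\nu|^2$, respectively.

**Lemma 3.2.** *We have $\Theta_M=\arg P(FM)$, $|\nabla\Theta_M|^2\le E_M$, and*
$$E_M=\xi\times\nabla\Theta_M-Q,\qquad(\det M)|\xi|^2\le4|P(FM)|^2E_M. \tag{3.2}$$

**Proof.** Since $G\nu/\nu=P(G)+P'(G)\bar\nu^2$ for $|\nu|=1$, the average of $\arg(G\nu/\nu)$ is $\arg P(G)$. Apply this to $G=FM$ and to $G=M$, noting that $P(M)>0$. This proves the first claim. The second follows from Jensen's inequality, and (3.2)$_1$ is the average of (3.1).

By (2.7),
$$|\xi|^2=\sum_k(Fe_2\cdot\partial_kFe_1-Fe_1\cdot\partial_kFe_2)^2.$$
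Each bracket is unchanged if $F$ is replaced by $G=R_1FMR_2/\sqrt{\det M}$, with constant rotations $R_1,R_2$. Choose these so that $G=\operatorname{diag}(a,1/a)$ at the given point. An elementary integration gives
$$E_M=\frac1{a+a^{-1}}\sum_k\big(a^{-1}|\partial_kGe_1|^2+a|\partial_kGe_2|^2\big).$$
The Cauchy–Schwarz inequality now yields $|\xi|^2\le(a+a^{-1})^2E_M$, which is (3.2)$_2$. □

Next we pass to a frame adapted to the boundary. Let $\delta=\operatorname{dist}(\cdot,\partial\Omega)$. In a thin collar $\{\delta<\delta_0\}$, put $n=\nabla\delta$ and $\tau=-in=e^{i\phi}$. Then $\nabla\phi=\kappa\tau$ and $\operatorname{div}\tau=0$, where $\kappa$ is the curvature of the level curves of $\delta$. By convexity $\kappa\ge0$, and we take $\delta_0$ so small that $\kappa\delta\le1/2$. Define
$$v=F\tau=\ell e^{i\theta},\qquad w=Fn,\qquad\sigma=v\cdot w,\qquad T=\frac{|\nabla v|^2}{\ell^2}=|\nabla\log\ell|^2+|\nabla\theta|^2.$$
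The angles $\phi$ and $\theta$ are defined locally, and their gradients globally in the collar. On $\partial\Omega$, the quantities $\ell$ and $\theta$ are prescribed by $v=A\tau$.

Incompressibility gives $\bar vw=\sigma+i$, and hence $\ell^2|w|^2=1+\sigma^2$. Moreover,
$$\nabla^2f[\tau,\tau]=\partial_\tau v-\kappa w,\qquad\nabla^2f[\tau,n]=\partial_nv=\partial_\tau w+\kappa v.$$
Together with (2.7), these imply
$$\begin{aligned}\partial_\tau\sigma&=w\cdot\partial_\tau v+v\cdot\partial_nv-\kappa\ell^2,\\ \xi\cdot n&=v\cdot\partial_nv-w\cdot\partial_\tau v+\kappa|w|^2,\\ \xi\cdot\tau+\partial_n\sigma&=2w\cdot\partial_nv=\partial_\tau|w|^2+2\kappa\sigma.\end{aligned}\tag{3.3}$$

**Lemma 3.3.** *In the collar,*
$$\xi\times\nabla\theta-Q=T-\kappa\ell^{-2}\partial_\tau\sigma-\kappa^2, \tag{3.4}$$
$$q=W\nabla\theta-\tfrac12\ell^{-2}\nabla\sigma-\nabla\phi, \tag{3.5}$$
$$T=-\nabla p\times\nabla\theta-\tfrac12\nabla\sigma\times\nabla\ell^{-2}+g\times\nabla\theta+\kappa\ell^{-2}\partial_\tau\sigma+\kappa^2. \tag{3.6}$$

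**Proof.** Apply (3.1) with $\nu$ equal to the value of $\tau$ at the given point. There $\nabla\theta=\nabla\vartheta_\nu+\kappa\ell^{-2}\tau$, so that
$$\xi\times\nabla\theta-Q=\ell^{-2}\big(|\partial_\tau v-\kappa w|^2+|\partial_nv|^2-\kappa\,\xi\cdot n\big).$$
Now (3.3)$_{1,2}$ give (3.4). Next,
$$2q_j=v\times\partial_jv+w\times\partial_jw-2\partial_j\phi,$$
where $v\times\partial_jv=\ell^2\partial_j\theta$ and $w\times\partial_jw=|w|^2\partial_j\theta-\ell^{-2}\partial_j\sigma$. This is (3.5). Finally, insert the curl of (3.5) and $\xi=\nabla W-\nabla p+g$ into (3.4) to obtain (3.6). □

## 4. The Tangential Estimate

**Proposition 4.1.** *There is a $\delta_1>0$, independent of the solution, such that*
$$\int_{\{\delta<\delta_1\}}T+\int_\Omega\delta^2\frac{|\xi|^2}{W}\le C. \tag{4.1}$$

**Proof.** Choose a smooth function $\mu_3$ with $0<\mu_3\le1$ in $\Omega$, equal to $\delta^2$ near $\partial\Omega$ and to $1$ where $\delta\ge\delta_0/2$. Put
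$$\mu_1=(1-\mu_3)(1-\kappa\delta),\qquad\mu_2=(1-\mu_3)\kappa\delta,$$
extended by zero outside the collar. The three weights are nonnegative and sum to one. In the collar,
$$\mu_1=1+O(\delta),\qquad\nabla\mu_2=\kappa n+O(\delta),\qquad\nabla\mu_3=O(\delta). \tag{4.2}$$
Let $M=\delta\,\tau\otimes\tau+n\otimes n$, and define
$$\Theta_1=\vartheta_\tau,\quad\Theta_2=\Theta_M,\quad\Theta_3=\Theta_I,\qquad E_1=T,\quad E_2=E_M,\quad E_3=E_I.$$
Here $E_M$ is computed at each point with $M$ frozen there. Set
$$\Theta=\sum\mu_i\Theta_i,\qquad D=\sum\mu_iE_i.$$
By (3.2), $|\xi|^2\le2|F|^2E_3$. It therefore suffices to show that $\int_\Omega D\le C$.

*Step 1: pointwise bounds.* Let $m=w/v=(\sigma+i)/\ell^2$ and $k=1/|m+i\delta|$, so that $\delta k<1$. We have
$$2P(FM)=-i(w+i\delta v)/\tau,$$
and hence $\Theta_2-\Theta_1=\arg(m+i\delta)-\pi/2$. Since $\arg m=\pi/2-\arctan\sigma$ and $|m/(m+i\delta)-1|=\delta k$,
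$$\Theta_2-\Theta_1=-\arctan\sigma+O(\delta k). \tag{4.3}$$
The part of $\nabla\Theta_2$ that comes from the variation of $M$ is $O(1+k)$. Indeed, with $F$ frozen, the derivatives of $w+i\delta v$ along $\tau$ and $n$ are $\kappa(-v+i\delta w)$ and $iv$. The differences $\Theta_i-\Theta_j$ are bounded by $\pi$, so Lemma 3.2 gives
$$|\nabla\Theta|\le C(1+\sqrt D). \tag{4.4}$$

We also claim that
$$(\delta+\kappa\delta k)|\xi|\le C|F|\sqrt D. \tag{4.5}$$
The bound for $\delta|\xi|$ follows from $\mu_3\ge\delta^2/C$. By (3.2), $\sqrt\delta\,k|\xi|\le\ell\sqrt{E_2}$. This bounds $\kappa\delta k|\xi|$ where $\mu_3\le1/2$, because $\mu_2\ge\kappa\delta/2$ there. Where $\mu_3>1/2$, we use $\delta k<1$ and $|\xi|^2\le4|F|^2D$.

*Step 2: cancellation of the curvature term.* Outside the collar, $\xi\times\nabla\Theta-Q=D$. Inside it,
$$\xi\times\nabla\Theta-Q=\sum_i\mu_i(\xi\times\nabla\Theta_i-Q)+\sum_{i=2,3}(\Theta_i-\Theta_1)\,\xi\times\nabla\mu_i.$$
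Use $\nabla\Theta_1=\nabla\theta-\kappa\tau$, $\xi\times\tau=-\xi\cdot n$ and $\xi\times n=\xi\cdot\tau$, together with (3.2), (3.4), (4.2), (4.3) and (4.5). With $h=\mu_1\kappa$, we find
$$\xi\times\nabla\Theta-Q=D-h\big(\ell^{-2}\partial_\tau\sigma+(\arctan\sigma)\,\xi\cdot\tau\big)+h\,\xi\cdot n-h\kappa+O(|F|\sqrt D). \tag{4.6}$$
The terms $h\,\xi\cdot n$ and $h\kappa$ have bounded integrals, by (2.9).

Let $B(\sigma)=\int_0^\sigma\arctan s\,ds$. Since $\ell^{-2}\partial_\tau\sigma=|w|^2\partial_\tau\arctan\sigma$, identity (3.3)$_3$ gives
$$\ell^{-2}\partial_\tau\sigma+(\arctan\sigma)\,\xi\cdot\tau=\partial_\tau\big(|w|^2\arctan\sigma\big)-\partial_nB(\sigma)+2\kappa\sigma\arctan\sigma.$$
The quantities $|w|^2\arctan\sigma$, $B(\sigma)$ and $\sigma\arctan\sigma$ are all $O(W)$. Multiply by $h$, integrate by parts and use (2.6). The second term on the right side of (4.6) then has a bounded integral as well. Thus
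$$\int_\Omega D\le\int_\Omega\xi\times\nabla\Theta-\int_\Omega Q+C+C\int_\Omega|F|\sqrt D. \tag{4.7}$$

*Step 3: use of equilibrium.* By (3.5) and an integration by parts along the boundary,
$$\int_\Omega Q=\int_{\partial\Omega}\big(W\partial_\tau\theta+\tfrac12\sigma\,\partial_\tau\ell^{-2}-\kappa\big).$$
This is bounded, by (2.6) and the boundary condition.

On $\partial\Omega$ we have $\Theta=\arg(A\tau/\tau)$. Extend this function to a smooth $\Theta_0$ with $\|\nabla\Theta_0\|_{C^1}\le C$. Then $\int_\Omega\nabla z\times\nabla(\Theta-\Theta_0)=0$. By (2.8), (2.9) and (4.4),
$$\int_\Omega\xi\times\nabla\Theta=\int_\Omega\xi\times\nabla\Theta_0+\int_\Omega g\times\nabla(\Theta-\Theta_0)\le C+C\int_\Omega|F|\sqrt D.$$
Inserting this in (4.7), we conclude by Young's inequality and (2.6). □

## 5. Bounds on the Strain and the Pressure

**Proposition 5.1.** *We have $|F|+|p|\le C$ on $\bar\Omega$.*

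We prove this via three lemmas. Set
$$N=2+\max_{\bar\Omega}\big(|F|+|z|^{1/2}+|p|^{1/2}\big),$$
which is the same for $f$ and for $\hat f$. The constants below do not depend on $N$. Nečas' inequality, which bounds the $L^2$ norm of a function with zero mean by the $H^{-1}$ norm of its gradient, gives together with (2.6) and (2.8)
$$\|z\|_{L^2}+\|W\|_{L^2}\le C\|W\|_{L^2}\le CN. \tag{5.1}$$
Hence the function
$$H=T+N^{-2}(W+|z|)^2$$
has a bounded integral over $\{\delta<\delta_1\}$.

Fix $x_0\in\partial\Omega$ and a small $\rho_0<\delta_1$, independent of the solution. For $j\ge0$ let
$$\rho_j=2^{-j}\rho_0,\qquad D_j=\Omega\cap B(x_0,\rho_j),\qquad\hat D_j=A\Omega\cap B(Ax_0,\rho_j).$$
Define
$$t_j=\int_{D_j\setminus D_{j+1}}H+\int_{\hat D_j\setminus\hat D_{j+1}}\hat H,\qquad\varepsilon_j=2^{-j/2}+\sum_{i\ge0}2^{-|i-j|/2}\sqrt{t_i}.$$
Then $\sum t_j\le C$. We write $h_j$ for the mean of a function $h$ over $D_j$, and
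$$[h]_{s,j}=\Big(|D_j|^{-1}\int_{D_j}|h|^s\Big)^{1/s}.$$

Each $D_j$ is convex and contains a disc of radius comparable to $\rho_j$. After scaling, the inequalities of Sobolev, Poincaré, Korn and Trudinger [9, Ch. 7] therefore hold on $D_j$ with uniform constants. Since $\log\ell$ is bounded on $\partial\Omega$ and has bounded Dirichlet integral by (4.1), Trudinger's inequality gives
$$[\ell]_{8,j}+[\ell^{-1}]_{8,j}\le C. \tag{5.2}$$

**Lemma 5.2.** *For all $j\ge0$,*
$$[z-z_j]_{4,j}+[\sigma-\sigma_j]_{4,j}\le CN\varepsilon_j. \tag{5.3}$$
*Moreover, $\|z\|_{L^4(\Omega)}\le CN$.*

**Proof.** Consider the vector field $Y=\sigma\tau+zn$. In the frame $(\tau,n)$, the entries of $\operatorname{sym}\nabla Y$ are
$$\partial_\tau\sigma-\kappa z,\qquad\partial_nz,\qquad\tfrac12(\partial_\tau z+\partial_n\sigma+\kappa\sigma).$$
By (2.8) and (3.3), these involve derivatives of $v$ only, and
$$|\operatorname{sym}\nabla Y|\le C\big(|F||\nabla v|+W+|z|\big)\le CN(1+\ell)\sqrt H. \tag{5.4}$$
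Hölder's inequality and (5.2) bound the $L^{4/3}$ norm of $(1+\ell)\sqrt H$ on $D_i\setminus D_{i+1}$ by $C\sqrt{\rho_it_i}$. Hence
$$s_j:=\rho_j\big[N(1+\ell)\sqrt H\big]_{4/3,j}\le CN\sum_{i\ge j}2^{(j-i)/2}\sqrt{t_i}.$$

By Korn's inequality there are skew matrices $\omega_j$ with
$$\rho_j[\nabla Y-\omega_j]_{4/3,j}\le Cs_j.$$
It follows that $\rho_j|\omega_{j+1}-\omega_j|\le Cs_j$. Also $|\omega_0|\le C(s_0+\|Y\|_{L^2(D_0)})\le CN$, by (5.1). Summing, we obtain
$$\rho_j[\nabla Y]_{4/3,j}\le CN2^{-j}+C\sum_{i\le j}2^{i-j}s_i\le CN\varepsilon_j.$$
Since $|\nabla z|+|\nabla\sigma|\le C(|\nabla Y|+W+|z|)$, the Sobolev–Poincaré inequality gives (5.3).

The case $j=0$ and (5.1) bound $z$ by $CN$ in $L^4$ near the boundary. Away from the boundary, (4.1) and (2.8) bound $\nabla z$ by $CN$ in $L^2$, which gives the remaining claim. □

**Lemma 5.3.** *We have $|z|+|p|\le CN^{7/4}$ on $\partial\Omega$.*

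**Proof.** Let $L$ be the integer with $2^{L-1}<N\le2^L$, and let $j\ge L$. Since $f$ is $N$-Lipschitz, $f(D_j)\subset\hat D_{j-L}$. Also $f$ preserves area, and $|\hat D_{j-L}|\le CN^2|D_j|$. Let $\bar p$ be the mean of $p$ over $\hat D_{j-L}$. Lemma 5.2 for the inverse gives
$$[p-\bar p]_{4,j}\le CN^{1/2}\cdot N\varepsilon_{j-L}. \tag{5.5}$$

Because $\ell^{-1}\le|w|\le N$, identity (3.3)$_1$ shows that the last three terms of (3.6) are $O(N^2\sqrt T+1)$. Therefore
$$\tfrac12T\le-\nabla p\times\nabla\theta-\tfrac12\nabla\sigma\times\nabla\ell^{-2}+CN^4.$$
Multiply by a cut-off function $\eta$ that equals $1$ on $D_{j+1}$, vanishes outside $B(x_0,\rho_j)$, and satisfies $|\nabla\eta|\le C/\rho_j$. Replace $p$ by $p-\bar p$ and $\sigma$ by $\sigma-\sigma_j$, and integrate by parts. The terms on $\partial\Omega$ are $O(N^2\rho_j)$, since $\partial_\tau\theta$ and $\partial_\tau\ell^{-2}$ are bounded there. Thus
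$$\int_{D_{j+1}}T\le\frac C{\rho_j}\int_{D_j\setminus D_{j+1}}\big(|p-\bar p|+\ell^{-2}|\sigma-\sigma_j|\big)\sqrt T+CN^4\rho_j.$$
We apply Hölder's inequality with (5.2), (5.3), (5.5) and $\sqrt{t_j}\le\varepsilon_j$, and add the corresponding estimate for the inverse. Since $0\le H-T\le CN^2$, the result is
$$\sum_{i>j}t_i\le CN^{3/2}\big(\varepsilon_j^2+\varepsilon_{j-L}^2\big)+CN^42^{-j}\qquad(j\ge L). \tag{5.6}$$

Let $\beta=\gamma N^{-3/2}$, where $0<\gamma\le1/2$ is to be chosen, and put
$$\Sigma=\sum_{j\ge0}2^{\beta j}t_j.$$
This sum is finite because the solution is smooth. Young's convolution inequality gives
$$\sum_{j\ge0}2^{\beta j}\varepsilon_j^2\le C(1+\Sigma). \tag{5.7}$$
Multiply (5.6) by $2^{\beta j}$ and sum over $j\ge4L$. Note that $\beta L\le C$ and $N^42^{-4L}\le1$. The right side is then at most $CN^{3/2}(1+\Sigma)$. The left side equals
$$\sum_{i>4L}t_i\,\frac{2^{\beta i}-2^{4\beta L}}{2^\beta-1}\ \ge\ \frac{\Sigma-C}\beta.$$
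Hence $\Sigma\le C+C\gamma(1+\Sigma)$. Fixing $\gamma$ small, we obtain $\Sigma\le C$.

By (5.7) and the Cauchy–Schwarz inequality,
$$\sum_j\varepsilon_j\le C\beta^{-1/2}\le CN^{3/4}.$$
Now $|z_0|\le CN$ by (5.1), $|z_{j+1}-z_j|\le CN\varepsilon_j$ by (5.3), and $z_j\to z(x_0)$. Thus $|z(x_0)|\le CN^{7/4}$. The bound for $p$ follows from Remark 2.4. □

The last lemma is a divergence-form version of the maximum principles of [4].

**Lemma 5.4.** *With $r^2=|F|^2+2$,*
$$\operatorname{div}(\xi/r^2)\ge-|\xi|^2/r^4. \tag{5.8}$$

**Proof.** Write $f=(\varphi,\psi)$, and rotate coordinates so that $F=\operatorname{diag}(a,1/a)$ at the given point. Then $r=a+1/a$. Differentiating the constraint, we may put
$$X_1=-\psi_{12}=\varphi_{11}/a^2,\qquad X_2=-\varphi_{12}=a^2\psi_{22}.$$
By (2.7), $\xi_1=-X_1/a-a\varphi_{22}$ and $\xi_2=-aX_2-\psi_{11}/a$. Consequently,
$$\operatorname{div}\xi=|\nabla^2f|^2-|\Delta f|^2=4|X|^2+2aX_1\xi_1+2a^{-1}X_2\xi_2.$$
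Also $\nabla r^2=2\big((a^3-a^{-1})X_1,\ (a^{-3}-a)X_2\big)$. Therefore
$$r^2\operatorname{div}(\xi/r^2)=4|X|^2+\frac4rX\cdot\xi\ge-\frac{|\xi|^2}{r^2}.\qquad\square$$

**Proof of Proposition 5.1.** Choose $k_0=C_0N^{7/4}$, with $C_0\ge1$, so that $z<k_0$ on $\partial\Omega$. For $k\ge k_0$ let $A_k=\{z>k\}$. By Lemma 5.2,
$$|A_k|\le CN^4/k_0^4\le CN^{-3}. \tag{5.9}$$
Test (5.8) with $(e^{z-k}-1)_+$. Using $r^2\ge4$ and $\xi=\nabla z+g$, we find
$$\int_{A_k}e^{z-k}\frac{|\nabla z|^2}{r^2}\le\int_{A_k}e^{z-k}\frac{|g|^2}{r^2}\le C\int_{A_k}e^{z-k}.$$
For $\zeta=(e^{(z-k)/2}-1)_+$, this and Sobolev's inequality yield
$$\int_\Omega\zeta^2\le C|A_k|\int_\Omega|\nabla\zeta|^2\le CN^2|A_k|\int_{A_k}(1+\zeta^2).$$
We may assume that $N$ exceeds any fixed constant, since otherwise there is nothing to prove. By (5.9), the term in $\zeta^2$ on the right can then be absorbed. As $\zeta\ge(z-k)_+/2$, we obtain
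$$h^2|A_{k+h}|\le CN^2|A_k|^2\qquad(k\ge k_0,\ h>0).$$
Stampacchia's iteration lemma [15, Ch. II, Lemma B.1] gives
$$z\le k_0+CN|A_{k_0}|^{1/2}\le CN^{7/4}\quad\text{in }\Omega.$$
By Remark 2.4, also $p\le CN^{7/4}$. Since $z+p=W>0$, the quantities $W$, $|z|$ and $|p|$ are all at most $CN^{7/4}$. Hence $N^2\le CN^{7/4}$, and so $N\le C$. □

## 6. Solutions for Every Load

**Proof of Theorem 2.1.** We first note that local bounds on $F$, $p$, $\nabla F$ and $\nabla p$ imply local $C^{2,\alpha}\times C^{1,\alpha}$ bounds on $(f,p)$, up to the boundary. If $F_0$ is the value of $F$ at the center of a disc of radius $\rho$, then
$$\begin{aligned}\Delta f-(\operatorname{Cof}F_0)\nabla p&=\operatorname{Cof}(F-F_0)\nabla p-b,\\ \operatorname{Cof}F_0\cdot\nabla f&=2-\det(F-F_0).\end{aligned}$$
In the Schauder estimate for (2.5), the top-order seminorms on the right carry the factor $\sup|F-F_0|\le C\rho$. They are absorbed when $\rho$ is small. In view of Proposition 5.1, it remains to bound $|\nabla F|+|\nabla p|$.

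Suppose that, along a sequence of solutions with $|\lambda|\le\Lambda$, the maximum $K$ of $|\nabla F|+|\nabla p|$ tends to infinity. Let it be attained at $x_*$, and rescale:
$$\tilde f(x)=K\big(f(x_*+x/K)-f(x_*)\big),\qquad\tilde p(x)=p(x_*+x/K).$$
The rescaled solutions are locally bounded in $C^{2,\alpha}\times C^{1,\alpha}$, by the preceding observation, and the rescaled forces tend to zero. A subsequence converges locally in $C^2\times C^1$ to a solution $(f,p)$ with $b=0$, defined on the plane or on a half-plane. In the latter case $f$ is affine on the boundary. Both $F$ and $p$ are bounded, and $|\nabla F|+|\nabla p|=1$ at the origin.

Take a constant frame $(\tau,n)$, with $\tau$ parallel to the boundary if there is one. Then (3.6) reads
$$T=-\nabla p\times\nabla\theta-\tfrac12\nabla\sigma\times\nabla\ell^{-2},$$
and $\theta$ and $\ell$ are constant on the boundary. Multiplying by $\eta^2$, with $\eta$ compactly supported, and integrating by parts, we get
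$$\int\eta^2T\le C\int|\nabla\eta|^2.$$
Logarithmic cut-off functions show that $T=0$, so $v$ is constant. Since $\kappa=0$ and $g=0$, (2.8) and (3.3) give $\operatorname{sym}\nabla Y=0$ for $Y=\sigma\tau+zn$. A bounded infinitesimal rigid motion of a plane or half-plane is constant. Thus $\sigma$ and $z$ are constant, and so are $F$ and $p$. This is a contradiction. □

**Proof of Theorem 2.2.** We follow the continuation scheme of [12], for which Smale's degree modulo two [18] suffices. Write (2.2) as $\mathcal F(\lambda,u,p)=0$, where $\mathcal F:\mathbb R\times\mathcal X\to\mathcal Y$ is smooth. Wherever $\det F>0$, the derivative of $\mathcal F$ in $(u,p)$ has principal part (2.5), with variable coefficients. By the Schauder estimates it has finite-dimensional kernel and closed range, so its index is locally constant. At $(0,0,0)$ it is the Stokes operator, which is invertible.

Let $\lambda_1>0$; negative loads are treated in the same way. Let $\mathcal K$ be the set of solutions with $0\le\lambda\le\lambda_1$. Theorem 2.1, applied with a larger Hölder exponent, shows that $\mathcal K$ is compact. Suppose that the component $\mathcal K_0$ of $(0,0,0)$ in $\mathcal K$ does not meet $\{\lambda=\lambda_1\}$.

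The index is zero near $\mathcal K_0$, and Fredholm maps are locally proper [18]. By the separation lemma of [20, Ch. I], there is a relatively open neighborhood $\mathcal U$ of $\mathcal K_0$ in $[0,\lambda_1]\times\mathcal X$ with the following properties:

(i) On $\bar{\mathcal U}$, the map $\mathcal F$ is proper and its derivative in $(u,p)$ is Fredholm of index zero.

(ii) $\mathcal F$ has no zeros on the relative boundary of $\mathcal U$, and none in $\bar{\mathcal U}\cap\{\lambda=\lambda_1\}$.

By properness, (ii) persists for the equation $\mathcal F=y$ when $y\in\mathcal Y$ is small. By Lemma 2.3, properness and the inverse function theorem, this equation has exactly one solution in $\mathcal U\cap\{\lambda=0\}$, and that solution is nondegenerate. The Sard–Smale theorem allows us to take $y$ to be a regular value. Then $\mathcal U\cap\mathcal F^{-1}(y)$ is a compact one-dimensional manifold with exactly one boundary point, which is impossible. Hence $\mathcal K_0$ reaches $\lambda_1$. Smoothness and injectivity were noted in Section 2. □

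## 7. Concluding Remarks

Theorems 2.1 and 2.2 decide the alternative of [12] for problem (2.2), in the same Hölder spaces. The branch reaches every load, and no family of classical solutions, on that branch or elsewhere, blows up at a finite load. The branch may still turn back or bifurcate; we make no claim of uniqueness for $\lambda\neq0$.

The homogeneity of the boundary placement is essential only in Lemma 2.3. For any smooth placement of $\partial\Omega$ onto the boundary of a convex domain of the same area, the remaining arguments bound each classical solution in terms of the two integrals in (2.6). Existence for such data is thus reduced to an energy estimate.

The other hypotheses enter at specific points. Convexity gives the weight $\mu_2$ its sign in Section 4, and we do not know whether a star-shaped domain would suffice. Lemma 3.1 relies on both the dimension and the quadratic form of the stored energy. The alternative therefore remains open for other materials in the plane and for genuinely three-dimensional deformations.
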